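\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\newcommand{\CUT}{\mathrm{CUT}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}

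\title{Counting Perfect Lattices and Facets of the Cut Polytope\\ by Maximum Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the order of the logarithm of the number of perfect lattices. In dimension $n$, the number of similarity classes lies between $\exp((\frac34-o(1))n^2\log n)$ and $\exp((\frac54+o(1))n^2\log n)$. The best earlier lower bound known to us is about exponential in $n$.

The method shares an ingredient with the work of Do\u{g}an, Leake and Ravichandran, who compute volumes of spectrahedra using the maximum-entropy distribution on the positive semi-definite cone. We attach one such distribution to each perfect lattice and obtain an exact mass formula. A Gaussian approximation then shows that a random lattice is very close to a perfect one, which forces perfect lattices to be numerous.

As a second application, we prove that the cut polytope of the complete graph on $n$ vertices has $\exp(\Theta(n^2\log n))$ facets. The same order holds for the number of tight correlation Bell inequalities with $n$ settings per party.
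\end{abstract}

\tableofcontents

\section{Introduction}

Finding the densest lattice packing of spheres is one of the oldest problems in the geometry of numbers. Every locally densest lattice is \emph{perfect}, which means that its quadratic form is determined by its minimum and its minimal vectors. Voronoi \cite{Vor} proved that there are finitely many similarity classes of perfect lattices in each dimension, and gave an algorithm which solves the packing problem by listing them (see \cite{Mar,Sch}). Their number $p_n$ is therefore a lower bound on the cost of that algorithm. It equals $1,1,2,3,7,33,10916$ for $n=2,\dots,8$ \cite{DSV}, and $p_9=2\,237\,251\,040$ \cite{DSvW}.

We are concerned with the growth of $p_n$. Bacher \cite{Bac} proved that $\exp(n^{1-\epsilon})<p_n<\exp(n^{3+\epsilon})$ for large $n$, and van Woerden \cite{vW} improved the upper bound to $\exp(O(n^2\log n))$ by a volume argument in the positive semi-definite (PSD) cone. This leaves $\log p_n$ between roughly $n$ and $n^2\log n$, and we know of no later work that narrows the gap. We show that the larger order is the correct one.

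In \cite{DLR}, Do\u{g}an, Leake and Ravichandran adapt a method of Barvinok and Hartigan \cite{BH} to spectrahedra. The distribution of maximum entropy on the PSD cone with a given mean is a Wishart distribution, and its density is constant on a suitable slice of the cone. Volumes in that slice thus become probabilities, which they estimate by showing that a few linear statistics are nearly Gaussian. The Wishart distribution also appears in our count of facets. Perfect lattices correspond to the bounded facets of the convex hull of the matrices $xx^\top$ with $x\in\Z^n\setminus\{0\}$, and each facet lies in a slice on which one Wishart density is constant. Adding up the resulting probabilities gives an identity in which the number of terms is $p_n$.

Restricting $x$ to $\{\pm1\}^n$ gives the \emph{cut polytope}, whose facets are studied in combinatorial optimization \cite{DL} and, as Bell-type inequalities, in quantum theory \cite{Pit}. A $0/1$-polytope of dimension $m$ has $O((m-2)!)$ facets \cite{FKR}, and suitable random $0/1$-polytopes have $m^{\Omega(m)}$ facets \cite{BP,GGM}. The cut polytope is a standard candidate for an explicit $0/1$-polytope with very many facets (see \cite{Zie}), but we know of no earlier lower bound for it that is superexponential in the dimension. We prove that it too has $m^{\Theta(m)}$ facets.

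Several other ideas in the proofs have earlier sources. Bounding a number of facets by the least volume of an integer simplex is B\'ar\'any's argument (see \cite{Zie}), and it is also the basis of \cite{vW}. B\'ar\'any and P\'or \cite{BP} obtain many facets by showing that each one accounts for little of the boundary. Klartag \cite{Kla} deforms an empty ellipsoid inside a random lattice until it touches many lattice points. We choose the ellipsoid by linear programming, and we need to control how far it moves.

\section{Main Results}\label{sec:results}

Let $\Sym(n)$ be the space of real symmetric $n\times n$ matrices, let $D=\binom{n+1}{2}$ be its dimension, and let $\PD(n)$ be the cone of positive definite matrices. For $Q\in\PD(n)$ write
\[
Q[x]=x^\top Qx,\qquad \lambda(Q)=\min_{x\in\Z^n\setminus\{0\}}Q[x],\qquad \gamma(Q)=\frac{\lambda(Q)}{\det(Q)^{1/n}},
\]
and let $\Min(Q)$ be the set of $x$ attaining the minimum. The form $Q$, or a lattice with Gram matrix $Q$, is \emph{perfect} if the matrices $xx^\top$ with $x\in\Min(Q)$ span $\Sym(n)$. We count perfect forms up to scaling and the action of $\GL_n(\Z)$. Throughout, $n$ is sufficiently large, and $c,C$ are positive absolute constants which may change from line to line. The results below are proved in Section~\ref{sec:proofs}.

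\subsection{The number of perfect lattices}

\begin{theorem}[Main counting result]\label{thm:perfect}
The number of similarity classes of perfect lattices satisfies
\[
\tfrac34\,n^2\log n-O(n^2\log\log n)\;\le\;\log p_n\;\le\;\tfrac54\,n^2\log n+O(n^2).
\]
\end{theorem}

The reason for the lower bound is that perfect lattices are spread finely through the space of all lattices. In the next statement $\|\cdot\|_F$ is the Frobenius norm, so the identity has norm $\sqrt n$.

\begin{theorem}[Main approximation result]\label{thm:near}
Let $\Lambda\subset\R^n$ be a Haar-random lattice of covolume one. With probability at least $1-13/n$, there is an invertible matrix $T$ such that $T\Lambda$ is perfect and $\|T-I\|_F\le C\log n$.
\end{theorem}

Two natural subfamilies have the same order of growth. Let $g_n$ count the classes of perfect lattices that are generated by their minimal vectors. Let $e_n$ count the classes of \emph{extreme} lattices, which are the local maxima of the packing density.

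\begin{corollary}\label{cor:sub}
We have $\log g_n\ge(\frac14-o(1))n^2\log n$ and $\log e_n\ge(\frac12-o(1))n^2\log n$. In particular, both logarithms are $\Theta(n^2\log n)$.
\end{corollary}

\subsection{Facets of the cut polytope}

Put $m=\binom n2$ and $\varphi(x)=(x_ix_j)_{i<j}\in\R^m$. Up to an affine isomorphism, the cut polytope is
\[
\CUT_n=\conv\{\varphi(x):x\in\{\pm1\}^n\}.
\]

\begin{theorem}\label{thm:cut}
The number $f_n$ of facets of $\CUT_n$ satisfies
\[
\tfrac1{40}\,n^2\log n-O(n^2\log\log n)\;\le\;\log f_n\;\le\;\tfrac34\,n^2\log n+O(n^2).
\]
\end{theorem}

The tight correlation Bell inequalities for two parties, each with $n$ two-outcome measurements, are the facets of $\mathcal B_n=\conv\{uv^\top:u,v\in\{\pm1\}^n\}$.

\begin{corollary}\label{cor:bell}
The polytope $\mathcal B_n$ has $\exp(\Theta(n^2\log n))$ facets.
\end{corollary}

\begin{remark}
We determine the order of these logarithms, but not their leading constants. Remark~\ref{rem:gap} locates the gap in Theorem~\ref{thm:perfect}. The constant $\frac1{40}$ has not been optimized.
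\end{remark}

\section{Technical Overview}

Both problems ask for the number of facets of a convex hull of integer rank-one matrices. We describe the steps for lattices first, and then explain what changes for the cut polytope.

\subsection{Step 1: One maximum-entropy distribution for each facet}

A perfect form $Q$ has a \emph{Voronoi domain}, the cone spanned by the matrices $xx^\top$ with $x\in\Min(Q)$. These cones tile $\PD(n)$. On the domain of $Q$ we place the maximum-entropy density $e^{-\tr(QP)}$. The pieces fit together into one $\GL_n(\Z)$-invariant function, and integrating it over the space of lattices gives the mass formula (Theorem~\ref{thm:mass}). Every domain contains an integer simplex, so no term of this formula is very small. This gives the upper bound.

\subsection{Step 2: Gaussian approximation}

Given a random lattice, consider the positive definite form of least trace which is at least $1$ on all nonzero lattice vectors. It is perfect. We show that on the lattice vectors of nearly minimal length, every traceless quadratic form has roughly the low moments that it would have on a Gaussian vector. It therefore takes a noticeably negative value at one of them. A form far from a multiple of the identity would then be too small at that vector, so the optimal form is close to a multiple of the identity.

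\subsection{Step 3: From approximation to counting}

By Step 2, most of the space of lattices is covered by small neighborhoods of the centers of the Wishart distributions from Step 1. A Wishart matrix rarely falls in so small a neighborhood. Hence the mass formula must have many terms.

For the cut polytope, the role of the random lattice is played by a random face, given by one equation $b\cdot x=0$ with very large integer coefficients. We take a Gaussian direction $G$ and consider the vertices of this face which nearly maximize $G$. The approximation of Step 2 holds for these vertices as well, and it produces a facet whose normal, restricted to the face, is close to the restriction of $G$. A single facet can do this only for very few $G$.

\section{Maximum Entropy Distributions over Voronoi Domains}\label{sec:entropy}

We use the measure $\diff P=\prod_{i\le j}\diff P_{ij}$ on $\Sym(n)$. The volume of the unit ball of $\R^k$ is denoted by $\kappa_k$, and $(c/k)^{k/2}\le\kappa_k\le(2\pi e/k)^{k/2}$.

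\subsection{The Wishart distribution}

The map $P\mapsto gPg^\top$ multiplies $\diff P$ by $|\det g|^{n+1}$, and for $Q\in\PD(n)$ we have
\begin{equation}\label{eq:wishart}
\int_{\PD(n)}e^{-\tr(QP)}\,\diff P=\Gamma_n\det(Q)^{-\frac{n+1}2},\qquad 
\Gamma_n=\pi^{\frac{n(n-1)}4}\prod_{k=2}^{n+1}\Gamma\!\left(\tfrac k2\right).
\end{equation}
Stirling's formula gives $\log\Gamma_n=\frac14n^2\log n+O(n^2)$. Let $W_Q$ be a random matrix with density proportional to $e^{-\tr(QP)}$. It maximizes entropy among distributions on $\PD(n)$ with mean $\frac{n+1}2Q^{-1}$; see \cite[Section 4]{DLR}.

For a matrix $S$ with positive eigenvalues $s_1,\dots,s_n$ of average $\bar s$, define
\[
\delta(S)=\Big(\sum_{i}(s_i/\bar s-1)^2\Big)^{1/2}.
\]
If $S$ is symmetric, this is $\|S/\bar s-I\|_F$. We also apply $\delta$ to products $QP$ of positive definite matrices.

\begin{lemma}\label{lem:small}
For $Q\in\PD(n)$ and $r\ge1$, we have $\Prob(\delta(QW_Q)\le r)\le(Cr)^D/\Gamma_n$.
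\end{lemma}

\begin{proof}
The matrix $Q^{1/2}W_QQ^{1/2}$ is distributed as $W_I$, so we may take $Q=I$. On the slice $\tr P=t$ the density equals $e^{-t}/\Gamma_n$, and the event lies in a Frobenius ball of dimension $D-1$ and radius $rt/n$. Frobenius volume dominates $\diff P$, and the slices are spaced by $\diff t/\sqrt n\le\diff t$. The probability is therefore at most
\[
\frac1{\Gamma_n}\int_0^\infty e^{-t}\kappa_{D-1}(rt/n)^{D-1}\,\diff t=\frac{\kappa_{D-1}(D-1)!\,(r/n)^{D-1}}{\Gamma_n}.
\]
Now use $\kappa_{D-1}\le(C/n)^{D-1}$ and $(D-1)!\le n^{2(D-1)}$.
\end{proof}

The same distribution gives the known volume of the \emph{elliptope} $\mathcal E_n\subset\R^m$, the spectrahedron of PSD matrices with unit diagonal (see \cite{Joe}, and \cite{ADD} for its relation to the cut polytope).

\begin{lemma}\label{lem:elliptope}
We have $\vol(\mathcal E_n)=\Gamma_n/\Gamma(\frac{n+1}2)^n=\exp(-\frac14n^2\log n+O(n^2))$.
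\end{lemma}

\begin{proof}
The density $e^{-\tr P}$ is constant on the slice with diagonal $(t_1,\dots,t_n)$, and this slice has volume $\vol(\mathcal E_n)\prod_it_i^{(n-1)/2}$. Integrate over the $t_i$ and compare with \eqref{eq:wishart}.
\end{proof}

\subsection{The mass formula}

From now on, perfect forms are scaled so that $\lambda(Q)=1$. Let $\mathcal V(Q)$ be the Voronoi domain of $Q$, and let $\Aut Q$ be the stabilizer of $Q$ in $\GL_n(\Z)$. We use the following classical facts.

\begin{enumerate}
\item[(F1)] The domains $\mathcal V(Q)$ of the perfect forms cover $\PD(n)$, have pairwise disjoint interiors, and fall into finitely many orbits under $P\mapsto UPU^\top$, $U\in\GL_n(\Z)$ \cite{Vor}, \cite[Chapter 3]{Sch}.
\item[(F2)] Let $\mathcal F$ be the cone of Minkowski-reduced forms, a fundamental domain for this action. Then \cite{Min}
\[
v_n:=\vol\{P\in\mathcal F:\det P\le1\}=\frac2{n+1}\prod_{k=2}^n\pi^{-k/2}\,\Gamma\!\left(\tfrac k2\right)\zeta(k).
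\]
In particular, $\log v_n=\frac14n^2\log n+O(n^2)$.
\item[(F3)] Every $Q\in\PD(n)$ has $\gamma(Q)\le n$, by Minkowski's convex body theorem. Also $2\le|\Aut Q|\le3^{n^2}$, since finite subgroups of $\GL_n(\Z)$ inject into $\GL_n(\Z/3\Z)$.
\end{enumerate}

Let $\mathcal R=\{Q\in\PD(n):\lambda(Q)\ge1\}$ and define $h(P)=\inf_{Q\in\mathcal R}\tr(QP)$. If $P=\sum_xt_xxx^\top\in\mathcal V(Q)$, then every $Q'\in\mathcal R$ has $\tr(Q'P)\ge\sum_xt_x=\tr(QP)$. Hence
\begin{equation}\label{eq:h}
h(P)=\tr(QP)\qquad\text{for }P\in\mathcal V(Q).
\end{equation}
Let $\mu$ be the distribution of $P/\det(P)^{1/n}$ when $P$ is uniform in the set of (F2). Since $\diff P$ is $\SL_n(\R)$-invariant, $\mu$ is the invariant probability measure on classes of forms of determinant one. In particular, if $g\Z^n$ is a Haar-random lattice of covolume one, then the class of $(g^\top g)^{-1}$ has distribution $\mu$.

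\begin{theorem}[Mass formula]\label{thm:mass}
Let $f\ge0$ be a measurable function on $\PD(n)$ which is invariant under scaling and under $\GL_n(\Z)$. Then
\[
v_n\,D!\;\E_\mu\big[f\,h^{-D}\big]=\sum_Q\frac2{|\Aut Q|}\;\Gamma_n\,\gamma(Q)^D\;\E\big[f(W_Q)\,\one\{W_Q\in\mathcal V(Q)\}\big],
\]
where $Q$ runs over representatives of the $p_n$ classes of perfect forms.
\end{theorem}

\begin{proof}
We compute $\int_{\mathcal F}fe^{-h}\,\diff P$ in two ways. Writing $P=tP_0$ with $\det P_0=1$, we have $\diff P=v_nDt^{D-1}\,\diff t\,\diff\mu(P_0)$. Since $h$ is homogeneous of degree one, integrating in $t$ gives the left side.

The function $fe^{-h}$ is invariant, and $\GL_n(\Z)/\{\pm I\}$ acts freely outside a null set. By (F1), the stabilizer of $\mathcal V(Q)$ in this group has order $|\Aut Q|/2$. So by (F1) and \eqref{eq:h}, the integral also equals
\begin{equation}\label{eq:unfold}
\sum_Q\frac2{|\Aut Q|}\int_{\mathcal V(Q)}f(P)\,e^{-\tr(QP)}\,\diff P.
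\end{equation}
This is the right side, by \eqref{eq:wishart} and the identity $\det(Q)^{-(n+1)/2}=\gamma(Q)^D$.
\end{proof}

\section{Basic Examples}

\subsection{Binary forms}

For $n=2$ the mass formula can be checked by hand. The reduced cone is $0\le2P_{12}\le P_{11}\le P_{22}$, and on it $h(P)=P_{11}+P_{22}-P_{12}$. Direct integration gives $\int_{\mathcal F}e^{-h}\,\diff P=\frac16$. The only perfect lattice is the hexagonal one. It has $12$ automorphisms and its domain is a unimodular simplicial cone, so \eqref{eq:unfold} with $f=1$ equals $\frac2{12}$.

\subsection{Overlattices of a root lattice}

The next family is elementary. It is too small to give Theorem~\ref{thm:perfect}, but all its members are extreme. The proof is the averaging argument familiar from the Minkowski--Hlawka theorem (see \cite{Loe}).

\begin{proposition}\label{prop:extreme}
We have $\log e_n\ge\frac12n^2\log n-O(n^2)$.
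\end{proposition}

\begin{proof}
The root lattice $A_n$ is extreme, has minimal vectors of length $\sqrt2$, and has $2(n+1)!$ automorphisms \cite{Mar}. Its covolume is at least $1$ and its covering radius is at most $n$. Put $V=2^{n/2}\kappa_n$ and choose a prime $\ell$ between $1/(8V)$ and $1/(4V)$. Then $\log\ell=\frac n2\log n+O(n)$. Comparing volumes of Voronoi cells, the number of points of $\frac1\ell A_n$ of length at most $\sqrt2$ is at most
\[
\ell^n\kappa_n(\sqrt2+n/\ell)^n\le2V\ell^n\le\tfrac12\ell^{n-1}.
\]
There are at least $\ell^{n-1}$ lattices containing $A_n$ with index $\ell$, and each point of $\frac1\ell A_n\setminus A_n$ lies in exactly one of them. So at least $\frac12\ell^{n-1}$ of them have the same minimal vectors as $A_n$.

By Voronoi's theorem, a lattice is extreme if and only if it is perfect and eutactic \cite{Mar}. Both properties depend only on the minimal vectors, so all these lattices are extreme. A similarity between two of them permutes the roots and is an automorphism of $A_n$. Therefore $e_n\ge\ell^{n-1}/(4(n+1)!)$.
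\end{proof}

\section{Proofs of the Main Technical Results}\label{sec:technical}

The lower bounds in Theorems~\ref{thm:perfect} and~\ref{thm:cut} rest on the two results of this section.

\begin{theorem}[Technical result for lattices]\label{thm:tech1}
With $\mu$-probability at least $1-13/n$, the form $P$ satisfies $h(P)\le40$, and every $Q\in\mathcal R$ with $\tr(QP)=h(P)$ satisfies $\delta(QP)\le C\log n$.
\end{theorem}

For the second result, we regard $A\in\R^m$ also as a symmetric matrix with zero diagonal. We write $|A|$ for its Euclidean norm in $\R^m$ and $A(x)=\langle A,\varphi(x)\rangle$. The symbol $\E_x$ denotes the average over $\{\pm1\}^n$, so $\E_xA(x)=0$ and $\E_xA(x)^2=|A|^2$. It follows that the origin is interior to $\CUT_n$. Every facet thus has a unique \emph{normal} $J$, for which the facet inequality reads $\langle J,z\rangle\le1$. For $b\in\Z^n$ let
\[
\mathcal K_b=\{A\in\R^m:Ab=0\},
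\]
a subspace of dimension at least $m-n$. Let $A_b$ denote the orthogonal projection of $A$ to $\mathcal K_b$.

\begin{theorem}[Technical result for cuts]\label{thm:tech2}
Let $G\in\R^m$ have independent $N(0,1/m)$ coordinates. There is a random $b\in\Z^n$, independent of $G$, such that with probability $1-o(1)$ some facet normal $J$ of $\CUT_n$ has $J_b\ne0$ and
\[
\dist(G_b,\R J_b)\le Cn^{-1/20}\log n.
\]
\end{theorem}

\subsection{A moment inequality}

Both proofs use the Gaussian approximation only through the following lemma.

\begin{lemma}\label{lem:moment}
If a random variable $Z$ takes finitely many values and satisfies $\Var Z\ge\frac14$ and $\E Z^4\le100$, then $\max Z\ge\E Z+\frac1{640}$.
\end{lemma}

\begin{proof}
Put $Y=Z-\E Z$, so that $\E Y^4\le16\,\E Z^4\le1600$. By H\"older's inequality, $\E|Y|\ge(\E Y^2)^{3/2}/(\E Y^4)^{1/2}\ge\frac1{320}$. As $\E Y=0$, we have $\max Y\ge\frac12\E|Y|$.
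\end{proof}

\subsection{Random lattices}

Let $\Lambda=g\Z^n$ be Haar-random of covolume one. For a bounded measurable $F$ with compact support, put $\widehat F=\sum_{v\in\Lambda\setminus\{0\}}F(v)$. The formulas of Siegel \cite{Sie} and Rogers \cite{Rog} state that, for $n\ge3$,
\[
\E\widehat F=\int F,\qquad \Var\widehat F=\sum_{j\ge1}\ \sum_{\substack{k\ne0\\ \gcd(j,k)=1}}\int F(jv)F(kv)\,\diff v.
\]
By Cauchy--Schwarz, $\Var\widehat F\le2\zeta(n/2)^2\int F^2\le3\int F^2$ when $n\ge6$.

\begin{proof}[Proof of Theorem~\ref{thm:tech1}]
Take $P=(g^\top g)^{-1}$. Let $R_0$ and $R_1$ be the radii of the balls of volume $1/n$ and $M=n^{10}$. Let $X$ be the set of nonzero $v\in\Lambda$ with $|v|\le R_1$, and write $\bar v=v/|v|$. With $\sigma$ the uniform probability measure on the sphere, define the tensors
\[
T_k=\frac1M\sum_{v\in X}\bar v^{\otimes k}-\int u^{\otimes k}\,\diff\sigma(u),\qquad k\in\{0,2,4,8\}.
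\]
Apply the variance bound to each coordinate of $T_k$ and sum. Since $\bar v^{\otimes k}$ has Euclidean norm one, this gives $\E|T_k|^2\le3/M$. By Markov's inequality and Siegel's formula, with probability at least $1-13/n$ all four tensors satisfy $|T_k|\le n^{-9/2}$, and $\Lambda$ has no nonzero vector shorter than $R_0$. We assume this from now on.

Let $E$ be symmetric and traceless with $\|E\|_F=1$. A standard Gaussian vector $\xi$ has $\E E[\xi]=0$, $\E E[\xi]^2=2$ and $\E E[\xi]^4=12+48\tr E^4\le60$. Dividing by the moments of $|\xi|$ shows that under $\sigma$ the variable $-nE[u]$ has mean $0$, second moment $2n/(n+2)$, and fourth moment at most $60$.

Now let $Z=-nE[\bar v]$ with $v$ uniform in $X$. For $j\in\{1,2,4\}$, the $j$-th moment of $Z$ differs from its value under $\sigma$ by $O(n^j|T_{2j}|+|T_0|)=o(1)$, uniformly in $E$. Lemma~\ref{lem:moment} and rescaling give:
\begin{equation}\label{eq:pin}
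\text{for every traceless $E$ there is $v\in X$ with }E[\bar v]\le-\frac{\|E\|_F}{700n}.
\end{equation}

The form $g^\top g/R_0^2$ lies in $\mathcal R$, so $h(P)\le n/R_0^2\le2\pi e\,n^{2/n}\le40$. Let $Q\in\mathcal R$ attain $h(P)$, and put $S=g^{-\top}Qg^{-1}$. This matrix is positive definite, has the same eigenvalues as $QP$, and satisfies $S[v]\ge1$ on $\Lambda\setminus\{0\}$. Write $S=t(I+E)$ with $E$ traceless. Then $t=h(P)/n\le R_0^{-2}$ and $\|E\|_F=\delta(QP)$. For the vector $v$ from \eqref{eq:pin},
\[
1\le S[v]=t|v|^2(1+E[\bar v])\le\frac{R_1^2}{R_0^2}\Big(1-\frac{\|E\|_F}{700n}\Big).
\]
Since $(R_1/R_0)^n=n^{11}$, we obtain $\|E\|_F\le700n(1-n^{-22/n})\le C\log n$.
\end{proof}

\subsection{A random face of the cut polytope}

The rest of this section proves Theorem~\ref{thm:tech2}. Fix the parameters
\[
s=n^{1/20},\qquad u=\frac{11\log n}{s},\qquad \epsilon=n^{-0.49},\qquad q=\Prob(N(0,1)\ge s)\ge e^{-s^2}.
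\]
Define $\eta$ and $L$ by $2^n\eta q=n^{10}$ and $\eta=2/(L\sqrt{2\pi n})$, so that $L=2^{n-o(n)}$. Choose $b$ from the lattice $\{b\in\Z^n:\sum_ib_i\text{ is even}\}$ with probability proportional to $e^{-|b|^2/2L^2}$. Put
\[
\beta=\frac b{L\sqrt n},\qquad X_b=\{x\in\{\pm1\}^n:b\cdot x=0\}.
\]
The points of $X_b$ are the perfect partitions of a random number partitioning instance, as in \cite{BCP}. For $x,y\in\{\pm1\}^n$ we write $\rho=x\cdot y/n$.

\begin{lemma}\label{lem:discrete}
Let $\psi$ be a polynomial on $\R^n$ of degree at most $200$ with coefficients of size $n^{O(1)}$. Let $\xi$ be a standard Gaussian vector in $\R^n$, and let $\xi_x$ be its projection to $x^\perp$. With additive errors $O(2^{-n/2})$,
\[
\E\psi(b/L)\approx\E\psi(\xi),\qquad \eta^{-1}\E\big[\psi(b/L)\one\{x\in X_b\}\big]\approx\E\psi(\xi_x),
\]
and for $x\ne\pm y$,
\[
\eta^{-2}\,\Prob(x,y\in X_b)\approx(1-\rho^2)^{-1/2}.
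\]
\end{lemma}

\begin{proof}
Let $\mathcal L\subset\R^n$ be a lattice of rank $k$ generated by vectors of length $\sqrt2$, so that its covering radius is at most $n$. Put $F(z)=\psi(z)e^{-|z|^2/2}$. If $|z'-z|\le n/L$, then
\[
|F(z')-F(z)|\le L^{-1}n^{O(1)}(1+|z|)^{O(1)}e^{-|z|^2/2+n|z|/L}.
\]
Integrate this over the Voronoi cells of $\mathcal L/L$. If $\xi_{\mathcal L}$ is a standard Gaussian vector in the span of $\mathcal L$, we obtain
\[
\frac{\operatorname{covol}(\mathcal L)}{(L\sqrt{2\pi})^k}\sum_{b\in\mathcal L}F(b/L)=\E\psi(\xi_{\mathcal L})+O(n^{O(1)}/L).
\]
We apply this to three lattices. The even-sum lattice has covolume $2$. Its intersection with $x^\perp$ is isometric to $A_{n-1}$, of covolume $\sqrt n$. If $x$ and $y$ agree in $j$ coordinates, with $0<j<n$, its intersection with $x^\perp\cap y^\perp$ is isometric to $A_{j-1}\oplus A_{n-j-1}$, of covolume $\sqrt{j(n-j)}=\frac n2\sqrt{1-\rho^2}$. Taking ratios gives the three estimates.
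\end{proof}

With probability $1-o(1)$ we have $G_b\ne0$ and
\begin{equation}\label{eq:flat}
\|G\|_{\op}\le\epsilon,\qquad \big||G|^2-1\big|\le\epsilon,\qquad \|\beta\|_\infty\le\epsilon,\qquad \big||\beta|^2-1\big|\le\epsilon.
\end{equation}
For $G$, this follows from Chebyshev's inequality and the standard bound $\|G\|_{\op}\le C/\sqrt n$. For $\beta$, use Lemma~\ref{lem:discrete} and Markov's inequality for $(b_i/L)^{200}$ and $(|\beta|^2-1)^2$.

Each $G(x)$ is a standard Gaussian, and $\Prob(G(x)>s+u)\le qe^{-su}$. The expected number of $x\in X_b$ with $G(x)>s+u$ is therefore at most $2\cdot2^n\eta q\,n^{-11}=2/n$. So with probability $1-o(1)$,
\begin{equation}\label{eq:top}
G(x)\le s+u\qquad\text{for all }x\in X_b.
\end{equation}
We study the near-maximizers and their normalized indicator,
\[
\mathcal T=\{x\in X_b:G(x)\ge s\},\qquad w(x)=\frac{\one\{x\in\mathcal T\}}{\eta q}.
\]

\subsection{Replacing the indicator by a polynomial}

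Let $H_k$ be the orthonormal Hermite polynomials, let $N$ be a standard Gaussian variable, and let $\phi$ be its density. Put $a_k=\E[H_k(N)\mid N\ge s]$ and $c_l=H_l(0)$. Then
\[
a_0=c_0=1,\qquad \sum_ka_k^2=\frac1q,\qquad \sum_lc_l^2\rho^l=(1-\rho^2)^{-1/2}\quad(|\rho|<1).
\]
We also need the bound
\begin{equation}\label{eq:ak}
|a_k|\le(2s)^k.
\end{equation}
Indeed, $\sqrt{k!}\,H_k(s)=\E(s+iN)^k$ gives $|H_k(s)|\le(s+\sqrt k)^k(e/k)^{k/2}\le(2s)^k$ for $k\ge1$. Moreover $a_k=H_{k-1}(s)\phi(s)/(q\sqrt k)$ and $\phi(s)/q\le2s$. Define
\[
\widetilde w(x)=\Big(\sum_{k\le9}a_kH_k(G(x))\Big)\Big(\sum_{l\le19}c_lH_l(\beta\cdot x)\Big).
\]

\begin{lemma}\label{lem:truncate}
With probability $1-o(1)$, every polynomial $F$ of degree at most $8$ on the cube satisfies
\[
\big|\E_x(w-\widetilde w)F\big|\le n^{-1/4}(\E_xF^2)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $R(x,y)=\E[(w-\widetilde w)(x)(w-\widetilde w)(y)]$, where the expectation is over $b$ and $G$. The variables $G(x)$ and $G(y)$ have correlation $r=(n\rho^2-1)/(n-1)$. Put
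\[
\alpha=\sum_{k}a_k^2r^k,\qquad \alpha_0=\sum_{k\le9}a_k^2r^k,\qquad \omega=(1-\rho^2)^{-1/2},\qquad \omega_0=\sum_{l\le19}c_l^2\rho^l.
\]
For standard Gaussians $N,N'$ with correlation $t$, we have $\E[H_k(N')\mid N]=t^kH_k(N)$. Combine this with Lemma~\ref{lem:discrete} and the independence of $b$ and $G$. For $x\ne\pm y$, and up to errors $O(2^{-n/3})$, we find that $\E\,w(x)w(y)$ equals $\alpha\omega$, while $\E\,w(x)\widetilde w(y)$ and $\E\,\widetilde w(x)\widetilde w(y)$ both equal $\alpha_0\omega_0$. Here we used $|\alpha|,|\alpha_0|\le1/q$. Thus
\[
R(x,y)=\alpha\omega-\alpha_0\omega_0+O(2^{-n/3})\qquad(x\ne\pm y).
\]
We bound the average of $|R|$ over all pairs by considering three ranges.

If $|\rho|\le n^{-0.3}$, then $|r|\le2(\rho^2+1/n)$ and $4s^2|r|\le\frac12$. By \eqref{eq:ak}, $|\alpha_0|\le2$ and $|\alpha-\alpha_0|\le2(4s^2|r|)^{10}$. Also $\omega\le2$ and $|\omega-\omega_0|\le2\rho^{20}$. The average of $\rho^{20}$ is $O(n^{-10})$, so these pairs contribute $O(s^{20}n^{-10})=O(n^{-9})$.

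The pairs with $|\rho|>n^{-0.3}$ and $x\ne\pm y$ form a fraction at most $2e^{-n^{0.4}/2}$ of all pairs. For them $\omega\le\sqrt n$, so $|R|\le C\sqrt n/q\le C\sqrt n\,e^{n^{0.1}}$. Their contribution is $o(n^{-9})$.

If $x=\pm y$, then $|R|\le2\E w(x)^2+2\E\widetilde w(x)^2\le C/(\eta q)=C2^nn^{-10}$. These pairs form a fraction $2^{1-n}$ and contribute $O(n^{-10})$.

It follows that every multilinear monomial $\chi$ satisfies $\E(\E_x(w-\widetilde w)\chi)^2\le Cn^{-9}$. There are at most $n^8$ such monomials of degree at most $8$. By Markov's inequality, the sum of the squares $(\E_x(w-\widetilde w)\chi)^2$ is at most $n^{-1/2}$ with probability $1-o(1)$. Parseval's identity and Cauchy--Schwarz finish the proof.
\end{proof}

\subsection{Gaussian approximation on the cube}

We use hypercontractivity in the following form: a polynomial $F$ of degree at most $k$ on the cube has $\|F\|_p\le(p-1)^{k/2}\|F\|_2$ for $p\ge2$ \cite[Theorem 9.21]{OD}. The next lemma is an instance of Stein's method for Rademacher polynomials, as in \cite{NPR}.

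\begin{lemma}\label{lem:stein}
Assume \eqref{eq:flat}. Let $E\in\mathcal K_b$ satisfy $|E|=1$ and $\langle E,G\rangle=0$, and put $U=G(x)$, $V=\beta\cdot x$ and $Z=E(x)$. For fixed $j,k,l\ge0$ with $(k,l)\ne(0,0)$,
\[
\E_x\big[H_k(U)H_l(V)Z^j\big]=O(\epsilon).
\]
\end{lemma}

\begin{proof}
We show that for every fixed polynomial $\psi$, evaluated at $Y=(U,V,Z)$,
\begin{equation}\label{eq:ibp}
\E_x[U\psi]=\E_x[\psi_U]+O(\epsilon),\qquad \E_x[V\psi]=\E_x[\psi_V]+O(\epsilon),
\end{equation}
where subscripts denote partial derivatives. The lemma then follows from the recursion $\sqrt kH_k(t)=tH_{k-1}(t)-H_{k-1}'(t)$.

Let $\partial_iF$ be half the difference between the values of $F$ at $x_i=1$ and at $x_i=-1$. Fourier expansion gives
\[
\E_x[UF]=\tfrac12\sum_i\E_x[\partial_iU\,\partial_iF],\qquad \E_x[VF]=\sum_i\E_x[\partial_iV\,\partial_iF].
\]
Put $\Delta_i=\partial_iY=((Gx)_i,\beta_i,(Ex)_i)$ and $\sigma_i^2=\E_x|\Delta_i|^2$. Then $\sum_i\sigma_i^2=2|G|^2+|\beta|^2+2\le8$. Flipping $x_i$ changes $Y$ by $-2x_i\Delta_i$, so Taylor's formula gives
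\[
\partial_i\big(\psi(Y)\big)=\nabla\psi(Y)\cdot\Delta_i+R_i,\qquad |R_i|\le C_\psi|\Delta_i|^2(1+|Y|+|\Delta_i|)^{\deg\psi}.
\]
By hypercontractivity and H\"older's inequality, $\|R_i\|_2=O(\sigma_i^2)$ and $\|\nabla\psi(Y)\|_2=O(1)$. By \eqref{eq:flat}, $\|\partial_iU\|_2\le\epsilon$ and $|\partial_iV|\le\epsilon$. So the terms $R_i$ contribute $O(\epsilon)$ in total.

For the main terms, recall that $x^\top Mx$ has mean $\tr M$ and variance at most $2\|M\|_F^2$. We have $\tr G^2=2|G|^2$ and $\tr(GE)=0$, while $\|G^2\|_F$, $\|GE\|_F$ and $|G\beta|$ are $O(\epsilon)$. Hence, with errors $O(\epsilon)$ in $L^2$,
\begin{gather*}
\sum_i(\partial_iU)^2=x^\top G^2x\approx2,\qquad \sum_i\partial_iU\,\partial_iV=\beta^\top Gx\approx0,\qquad \sum_i\partial_iU\,\partial_iZ=x^\top GEx\approx0,\\
\sum_i(\partial_iV)^2=|\beta|^2\approx1,\qquad \sum_i\partial_iV\,\partial_iZ=\beta^\top Ex=0.
\end{gather*}
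This proves \eqref{eq:ibp}.
\end{proof}

\begin{corollary}\label{cor:spread}
With probability $1-o(1)$, the set $\mathcal T$ is nonempty, and every $E\in\mathcal K_b$ orthogonal to $G$ satisfies
\[
\max_{x\in\mathcal T}E(x)\ge\frac1{|\mathcal T|}\sum_{x\in\mathcal T}E(x)+\frac{|E|}{640}.
\]
\end{corollary}

\begin{proof}
Assume \eqref{eq:flat} and the conclusion of Lemma~\ref{lem:truncate}, and take $|E|=1$ and $Z=E(x)$. For $0\le j\le4$, Lemmas~\ref{lem:truncate} and~\ref{lem:stein} together with \eqref{eq:ak} give
\[
\E_x[wZ^j]=\E_x[Z^j]+O(n^{-1/4}+s^9\epsilon)=\E_x[Z^j]+o(1),
\]
uniformly in $E$. The case $j=0$ shows that $\mathcal T\ne\emptyset$. Under the uniform distribution on $\mathcal T$, the variable $Z$ therefore has variance $1+o(1)$ and fourth moment at most $81+o(1)$. Apply Lemma~\ref{lem:moment}.
\end{proof}

\subsection{Locating the facet}

\begin{proof}[Proof of Theorem~\ref{thm:tech2}]
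Assume $G_b\ne0$, \eqref{eq:top} and the conclusion of Corollary~\ref{cor:spread}. The space $\mathcal K_b^\perp$ consists of the vectors $Y_a=(b_ia_j+b_ja_i)_{i<j}$ with $a\in\R^n$, and
\[
Y_a(x)=(b\cdot x)(a\cdot x)-b\cdot a.
\]
This has two consequences. First, $\varphi(x)-\varphi(y)\in\mathcal K_b$ for all $x,y\in X_b$. Second, $\conv\varphi(X_b)$ is the face of $\CUT_n$ on which $\langle Y_b,\cdot\rangle$ is minimal.

Let $z_0$ be the average of $\varphi(x)$ over $\mathcal T$. Let $\tau\ge0$ be maximal such that $z_1=z_0+\tau G_b\in\CUT_n$. Since $G_b\perp Y_b$, the point $z_1$ lies in the same face. By \eqref{eq:top} and the definition of $\mathcal T$,
\[
\tau|G_b|^2=\langle G,z_1\rangle-\langle G,z_0\rangle\le u.
\]
By the maximality of $\tau$, some facet normal $J$ has $\langle J,z_1\rangle=1$ and $\langle J,G_b\rangle>0$. We may thus write $J_b=\theta(G_b+E)$, where $\theta>0$ and $E\in\mathcal K_b$ is orthogonal to $G_b$, and hence to $G$. For $x\in\mathcal T$ we have $\varphi(x)-z_1\in\mathcal K_b$, and so
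\[
0\ge\theta^{-1}\langle J,\varphi(x)-z_1\rangle=\big(G(x)-\langle G,z_0\rangle\big)+\big(E(x)-\langle E,z_0\rangle\big)-\tau|G_b|^2.
\]
The first bracket is at least $-u$, so $E(x)-\langle E,z_0\rangle\le2u$ throughout $\mathcal T$. Corollary~\ref{cor:spread} now gives $|E|\le1280u$. Finally, $\dist(G_b,\R J_b)\le|E|$.
\end{proof}

\section{Proofs of the Main Results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:perfect}: The number of perfect lattices}

\paragraph{The upper bound.} Apply Theorem~\ref{thm:mass} with $f=1$. If $\det P=1$ and $P\in\mathcal V(Q)$, then the AM--GM inequality and (F3) give $h(P)\ge n\det(Q)^{1/n}\ge1$. The left side of the mass formula is therefore at most $v_nD!$.

For each perfect $Q$, choose $x_1,\dots,x_D\in\Min(Q)$ such that the matrices $x_ix_i^\top$ are linearly independent. The map $t\mapsto\sum_it_ix_ix_i^\top$ sends the positive orthant into $\mathcal V(Q)$, and it turns $\tr(QP)$ into $\sum_it_i$. Its Jacobian $\iota(Q)$ is a positive integer, and the corresponding integral in \eqref{eq:unfold} is at least $\iota(Q)$. Hence
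\begin{equation}\label{eq:index}
\sum_Q\frac{2\,\iota(Q)}{|\Aut Q|}\le v_nD!.
\end{equation}
By (F3), $p_n\le3^{n^2}v_nD!$. The bound follows from (F2) and $\log D!=n^2\log n+O(n^2)$.

\paragraph{The lower bound.} Let $f(P)$ be the indicator of the event that $P/\det(P)^{1/n}$ satisfies the conclusion of Theorem~\ref{thm:tech1}. The left side of the mass formula is at least $\frac12v_nD!\,40^{-D}$.

If $f(P)=1$ and $P\in\mathcal V(Q)$, then $\delta(QP)\le C\log n$ by \eqref{eq:h}. By Lemma~\ref{lem:small} and (F3), each term on the right side is therefore at most $n^D(C\log n)^D$. Since $v_n\ge(c\sqrt n)^D$ and $D!\ge(cn^2)^D$, we conclude that
\[
p_n\ge\frac{v_nD!}{(Cn\log n)^D}\ge\Big(\frac{c\,n^{3/2}}{\log n}\Big)^D.
\]
Taking logarithms completes the proof. \qed

\begin{remark}\label{rem:gap}
Hadamard's inequality gives $1\le\iota(Q)\le\gamma(Q)^D\le n^D$. By \eqref{eq:index}, at most $\exp((\frac34+o(1))n^2\log n)$ classes have $\iota(Q)\ge n^{(1-o(1))D}$. So the constant $\frac34$ is sharp unless most perfect forms have all these determinants far below the Hadamard bound. We do not know whether that happens.
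\end{remark}

\subsection{Proof of Theorem~\ref{thm:near}: Random lattices are nearly perfect}

Write $\Lambda=g\Z^n$ and $P=(g^\top g)^{-1}$, and choose a perfect $Q$ with $P\in\mathcal V(Q)$. Write $g^{-\top}Qg^{-1}=t(I+E)$ with $E$ traceless, and put $T=(I+E)^{1/2}$. The lattice $T\Lambda$ has Gram matrix $Q/t$, so it is perfect. Since $|\sqrt y-1|\le|y-1|$ for $y>0$, we have $\|T-I\|_F\le\|E\|_F=\delta(QP)$. Apply \eqref{eq:h} and Theorem~\ref{thm:tech1}. \qed

\subsection{Proof of Corollary~\ref{cor:sub}: Two subfamilies}

The bound for $e_n$ is Proposition~\ref{prop:extreme}, and $e_n,g_n\le p_n$. For $g_n$, let $\Lambda$ be perfect with minimum $1$, and let $\Lambda'$ be the sublattice generated by its minimal vectors. Then $\Lambda'$ is perfect and has covolume at most $1$. By (F3), $\Lambda$ has covolume at least $n^{-n/2}$. So the index of $\Lambda'$ in $\Lambda$ is at most $K=n^{n/2}$.

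By duality and the Hermite normal form, the number of lattices containing $\Lambda'$ with index at most $K$ is
\[
\sum_{k_1\cdots k_n\le K}\ \prod_{i=1}^nk_i^{\,i-1}\le K^{n+1}\prod_{j=2}^{n+1}\zeta(j)\le3n^D.
\]
Thus $g_n\ge p_n/(3n^D)$, and Theorem~\ref{thm:perfect} gives the claim. \qed

\subsection{Proof of Theorem~\ref{thm:cut}: The cut polytope}

\paragraph{The upper bound.} Consider a polytope in $\R^k$ with integer vertices and with the origin in its interior. The pyramids with apex $0$ over its facets have disjoint interiors, and each has volume at least $1/k!$. So the number of facets is at most $k!$ times the volume. Since $\CUT_n\subset\mathcal E_n$, Lemma~\ref{lem:elliptope} gives
\[
f_n\le m!\,\vol(\mathcal E_n)=\exp\big(\tfrac34n^2\log n+O(n^2)\big).
\]

\paragraph{The lower bound.} Put $t=Cn^{-1/20}\log n$. Fix $b$ and a facet normal $J$ with $J_b\ne0$. The component of $G_b$ orthogonal to $J_b$ is a Gaussian vector with covariance $I/m$ in a space of dimension $k\ge m-n-1$. Bounding its density by the maximum,
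\[
\Prob\big(\dist(G_b,\R J_b)\le t\mid b\big)\le\Big(\frac m{2\pi}\Big)^{k/2}\kappa_kt^k\le(2t)^{m-n-1}.
\]
Sum over the facets and average over $b$. Theorem~\ref{thm:tech2} gives $\frac12\le f_n(2t)^{m-n-1}$, which is the stated bound. \qed

\subsection{Proof of Corollary~\ref{cor:bell}: Bell inequalities}

The face of $\mathcal B_n$ on which the trace equals $n$ is $\conv\{uu^\top:u\in\{\pm1\}^n\}$, a copy of $\CUT_n$. Each facet of a face is its intersection with a facet of the whole polytope, so $\mathcal B_n$ has at least $f_n$ facets. On the other hand, $\mathcal B_n\subset[-1,1]^{n\times n}$ has integer vertices and contains the origin in its interior. The pyramid argument bounds its number of facets by $2^{n^2}(n^2)!$. \qed

\end{document}
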